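\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
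\newcommand{\rH}{\mathrm H}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tube}{\mathopen{]}Z\mathclose{[}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}

\title[Atkin--Swinnerton-Dyer congruences at one prime]
{Atkin--Swinnerton-Dyer congruences at one prime and correspondences on modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which cusp forms of weight two with algebraic coefficients, on a subgroup of finite index of the modular group, satisfy the congruences of Atkin and Swinnerton-Dyer at a given prime. When Frobenius has simple eigenvalues, we prove that such a form is an eigenform for algebraic correspondences on the modular curve. It follows that, at these primes, the $p$-adic bases of Atkin and Swinnerton-Dyer are transcendental if the genus is at least two and the Jacobian has only trivial endomorphisms. It also follows that a basis with algebraic coefficients which works at one such prime works at a set of primes of positive density. The proof is a transcendence argument on a $p$-adic tube around the graph of Frobenius.
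\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $\Gamma\subset\SL_2(\Z)$ be a subgroup of finite index. If $\Gamma$ is not a congruence subgroup, the space of cusp forms $S_k(\Gamma)$ has no useful theory of Hecke operators. Atkin and Swinnerton-Dyer \cite{ASD} discovered that a trace of this theory survives $p$-adically. In their examples, after extension of scalars to $\Qb_p$, the space has a basis whose normalized Fourier coefficients satisfy
\begin{equation}\label{eq:ASD}
a_{np}-A_p\,a_n+B_p\,a_{n/p}\equiv 0 \pmod{(np)^{k-1}}\qquad(n\geq1),
\end{equation}
where $B_p$ is $p^{k-1}$ up to a unit. Scholl \cite{Scholl} explained these congruences by means of $p$-adic cohomology.

The constants $A_p$ and $B_p$ are algebraic numbers, just as Hecke eigenvalues are. The basis, on the other hand, is produced by a $p$-adic limit, and in general it changes with $p$. There is no evident reason for its members to be modular forms in the usual sense, with coefficients in a number field. Sometimes they are. Li, Long and Yang \cite{LLY} found a noncongruence space with one algebraic basis that works at almost every prime, and further examples are given in \cite{ALL,ALLL}. In these examples the basis comes from extra symmetries of the group or of its motive. This leads to the following problem.

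\begin{question}\label{q:main}
Which cusp forms with algebraic coefficients satisfy \eqref{eq:ASD} at a given prime $p$? Can this happen by accident, in the absence of any symmetry?
\end{question}

We answer this question in weight two. Our method does not reach higher weights, where the question remains open (see \S\ref{s:higher}).

\subsection{From congruences to cycles}
A cusp form $f$ of weight two is a regular differential on the modular curve $X$ of $\Gamma$, or equivalently on its Jacobian $J$. A congruence such as \eqref{eq:ASD} says that the class of $f$ in the cohomology of $J$ modulo $p$ is killed by a polynomial $r_0+r_1F+\dots+r_mF^m$ in the Frobenius operator (Proposition~\ref{p:dictionary}). The $r_i$ can be taken algebraic. Hence, if $f$ has algebraic coefficients,
\[
\Omega=r_0\,\pr_0^*f+\dots+r_m\,\pr_m^*f
\]
is a differential on $J^{m+1}$ defined over a number field. Its class vanishes on an abelian subvariety which a priori exists only in characteristic $p$, namely the graph of the successive powers of Frobenius. We have to explain this vanishing in characteristic zero.

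\subsection{The complex analogue}
Suppose that a regular differential on an abelian variety over $\Qb$ has integral zero along a loop. W\"ustholz's analytic subgroup theorem \cite{Wus} then shows that the homology class of the loop comes from an abelian subvariety on which the differential vanishes identically. The tool we need is the same statement with the loop replaced by an abelian subvariety of the reduction modulo $p$. It is proved below as Theorem~\ref{t:lifting}.

\subsection{Main results}
We call a nonzero form $f\in S_2(\Gamma)$ with algebraic coefficients a \emph{geometric eigenform} if it spans an eigenspace of some $\Qb$-linear combination of algebraic correspondences on $X$. Newforms on $\Gamma_1(N)$ are examples, by the multiplicity one theorem.

Fix a number field $K$ over which $X$ and its cusp at infinity are defined. Good primes are defined in \S\ref{s:conventions}. They include all but finitely many of the primes of $K$ of degree one, hence almost all primes when $K=\Q$. We write $P_p$ for the characteristic polynomial of the Frobenius of $J$ at a good prime $p$.

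\begin{theorem}\label{t:A}
Let $p$ be a good prime such that $P_p$ has simple roots, and let $f\in S_2(\Gamma)$ be a nonzero form with algebraic coefficients. If $f$ satisfies the Atkin--Swinnerton-Dyer congruences at $p$, then $f$ is a geometric eigenform.

Conversely, a geometric eigenform satisfies these congruences at every good prime $p$ such that $J$ is ordinary at $p$ and all its endomorphisms are defined over $\Q_p$.
\end{theorem}

Here and below the congruences are understood up to a scalar multiple of $f$ (Definition~\ref{d:ASD}). The hypothesis on $P_p$ cannot be removed (Example~\ref{e:multiple}).

When $X$ has only trivial correspondences we obtain a transcendence theorem.

\begin{theorem}\label{t:B}
Suppose that $\End(J_{\Qb})=\Z$, and let $p$ be a good prime.
\begin{enumerate}
\item A linear congruence at $p$, of any length, which holds for one nonzero form with algebraic coefficients holds for all forms.
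\item If $P_p$ has more than two distinct roots, then every nonzero form over $\Qb_p$ which satisfies the Atkin--Swinnerton-Dyer congruences has two coefficients whose quotient is transcendental.
\end{enumerate}
\end{theorem}

Finally, the behaviour observed by Li, Long and Yang can be recognized at a single prime.

\begin{theorem}\label{t:C}
Let $L\supset K$ be a number field over which all endomorphisms of $J$ are defined. Suppose that a basis of $S_2(\Gamma)$ with algebraic coefficients satisfies the Atkin--Swinnerton-Dyer congruences at one good prime $p$ such that $P_p$ has simple roots. Then the same basis satisfies them at every good prime $\ell$ such that $L\subset\Q_\ell$. In particular it satisfies them at a set of primes of positive density.
\end{theorem}

All three statements are deduced from Theorem~\ref{t:hull}, which describes the congruences satisfied by a form with algebraic coefficients at any good prime, with no hypothesis on $P_p$.

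\subsection{Related work}
The relation between congruences in weight two and formal groups goes back to Cartier \cite{Cartier}. We use it in the crystalline form given by Katz \cite{Katz}, and \S\ref{s:frobenius} contains nothing essentially new. Atkin--Swinnerton-Dyer bases exist at ordinary primes, and Kibelbek \cite{Kib} showed that they can fail to exist at other primes. The survey \cite{LL} describes many examples of algebraic bases. Those results go from symmetries to congruences, and ours go in the opposite direction.

The closest earlier results in this direction are the algebraicity theorems of D.~and G.~Chudnovsky \cite{CC} and of Bost \cite{Bost}. They produce isogenies and abelian subvarieties from congruences, but they need infinitely many primes, because each prime contributes one term to a series which has to diverge. The $p$-adic analytic subgroup theorem (see \cite{FP}, and \cite{BSW} for a recent application) works at one prime. It concerns logarithms of algebraic points, and no such point is given in our situation. The period theorem announced in \cite{OpenAI} concerns complex periods and is not used here.

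Treating cycles in characteristic $p$, such as the graph of Frobenius, as objects against which de Rham classes have periods is the point of view of Andr\'e \cite{Andre} and of Ancona and Fr\u a\c til\u a \cite{AF}. Three other ideas in the proof are borrowed. The auxiliary function is required to be small rather than to vanish, as in Waldschmidt \cite{Wal}. Sections on an infinitesimal neighbourhood are counted by means of the conormal bundle, as in Hartshorne \cite{Har} and Bost \cite{Bost}. The argument ends with Philippon's zero estimate \cite{Phi}.

\subsection{Organization of the paper}
Notation is fixed in \S\ref{s:conventions}, and \S\ref{s:frobenius} translates congruences into linear algebra. In \S\ref{s:algebraic} we state Theorem~\ref{t:hull}, deduce the three theorems above and give examples. Its proof takes up the next two sections: \S\ref{s:tube} counts functions on a tube, and \S\ref{s:lifting} contains the transcendence argument. Higher weights are briefly discussed in \S\ref{s:higher}.

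\section{Conventions}\label{s:conventions}

\begin{enumerate}
\item \textbf{Primes.} We regard $\Qb$ as a subfield of $\C$. By a prime we mean an embedding $\Qb\subset\Qb_p$, which we denote simply by $p$. The valuation $\ord_p$ is normalized by $\ord_p(p)=1$. A power series is \emph{bounded} if its coefficients are $p$-adically bounded.

\item \textbf{Modular curves.} The compactified modular curve $X$ of $\Gamma$, its function $j$ and its cusp $\infty$ are defined over a number field $K$. We denote by $g$ the genus and by $\iota\colon X\to J$ the map to the Jacobian which sends $\infty$ to $0$. If $w$ is the width of the cusp, then for a suitable $\delta\in\Qb^\times$ the function $t=\delta e^{2\pi i z/w}$ is a formal parameter at $\infty$ defined over $K$. We identify a cusp form $f=\sum_{n\geq1}a_nt^n$ of weight two with the differential $f\,dt/t$. The forms with algebraic coefficients make up the space
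\[
S=\rH^0(X_{\Qb},\Omega^1)=\rH^0(J_{\Qb},\Omega^1)\ \subset\ H=\rH^1_{\dR}(J_{\Qb}).
\]
We put $S_p=S\otimes_{\Qb}\Qb_p$ and $H_p=H\otimes_{\Qb}\Qb_p$. As usual $a_n=0$ if $n$ is not an integer.

\item \textbf{Good primes.} An odd prime $p$ is \emph{good} if $K\subset\Q_p$ and $X$ has a smooth proper model $\cX$ over $\Z_p$ whose completion along $\infty$ is $\Spf\Z_p[[t]]$. The last condition excludes only finitely many residue characteristics. We denote by $\cJ$ the Jacobian of $\cX$.

Our proofs use only the triple $(X,\infty,t)$. They apply to any pointed curve over a number field with any formal parameter.

\item \textbf{Cohomology.} Let $A$ be an abelian variety over $\Qb$ with good reduction $\bar A$ at $p$. We identify $\rH^1_{\dR}(A)\otimes\Qb_p$ with the rigid cohomology $\rH^1_{\rig}(\bar A)$, taken with coefficients in $\Qb_p$. The latter agrees with crystalline cohomology \cite[Proposition 1.9]{Ber}, and it is an additive functor of $\bar A$. For a closed subvariety $Z\subset\bar A$, the space $\rH^1_{\rig}(Z)$ is the de Rham cohomology of the tube $\tube\subset A^{\mathrm{an}}$ of points reducing into $Z$, and pull-back to $Z$ is given by restriction of differential forms \cite[\S1]{Ber}.

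\item \textbf{Frobenius.} At a good prime, the Frobenius endomorphism of $\cJ_{\F_p}$ induces a semisimple $\Qb_p$-linear automorphism $F$ of $H_p$. We put $V=pF^{-1}$. The operators $F$ and $V$ have the same characteristic polynomial $P_p\in\Z[T]$, and $\det F=p^g$. We denote by $U\subset H_p$ the sum of the eigenspaces of $F$ whose eigenvalues are $p$-adic units. The prime is ordinary if $\dim U=g$.
\end{enumerate}

\section{Congruences and Frobenius}\label{s:frobenius}

In this section $p$ is a good prime. We express the congruences satisfied by a form in terms of the action of $V$ on $H_p/U$.

\begin{definition}\label{d:ASD}
Let $Q=c_0T^r+c_1T^{r-1}+\dots+c_r\in\Qb_p[T]$. A form $f=\sum a_nt^n\in S_p$ \emph{satisfies the linear congruence $Q$} if the numbers
\[
\frac{c_0a_m+c_1a_{m/p}+\dots+c_ra_{m/p^r}}{m}\qquad(m\geq1)
\]
are $p$-adically bounded. It \emph{satisfies the Atkin--Swinnerton-Dyer congruences} if it satisfies $T^2-A_pT+B_p$ for some $A_p,B_p\in\Qb_p$ with $\ord_p(A_p)\geq0$ and $\ord_p(B_p)=1$. If moreover $f\neq0$, we call $f$ an \emph{ASD form}.
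\end{definition}

Thus $f$ is an ASD form exactly when a nonzero multiple of $f$ satisfies \eqref{eq:ASD} with $k=2$. We do not assume that $A_p$ and $B_p$ are algebraic.

Choose coordinates $x=(x_1,\dots,x_g)$ on the formal group $\widehat\cJ$ over $\Z_p$, and write $x^p=(x_1^p,\dots,x_g^p)$. We use the following comparison between crystalline cohomology and the Dieudonn\'e module of $\widehat\cJ$.

\begin{theorem}[{\cite[\S\S5.1 and 5.7]{Katz}}]\label{t:katz}
Formal integration defines a linear map $\eta\mapsto\lambda_\eta$ from $H_p$ to the space of power series in $x$ modulo bounded series. For $\eta\in S_p$, the class $\lambda_\eta$ is represented by the formal primitive of $\eta$. For all $\eta$ one has $\lambda_{F\eta}(x)=\lambda_\eta(x^p)$. The kernel of this map is $U$.
\end{theorem}

\begin{proposition}\label{p:dictionary}
A form $f\in S_p$ satisfies the linear congruence $Q$ if and only if $Q(V)f\in U$.
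\end{proposition}

\begin{proof}
Let $\lambda(x)$ be the primitive of $f$ on $\widehat\cJ$ with $\lambda(0)=0$. It is additive for the group law $\oplus$, its partial derivatives are bounded, and $\lambda(\iota(t))=\sum a_nt^n/n$. Put
\[
\mu(x)=\sum_{i=0}^r c_ip^{-i}\lambda(x^{p^i}).
\]
This series represents $\lambda_\eta$ for $\eta=V^{-r}Q(V)f$. By Theorem~\ref{t:katz}, it is bounded if and only if $Q(V)f\in U$.

Let $u,u'$ be two $g$-tuples of series over $\Z_p$ without constant term, congruent modulo $p$. Then $\lambda(u)-\lambda(u')$ is bounded, by Taylor's formula and the integrality of $p^n/n!$. Applying this to $\iota(t)^{p^i}\equiv\iota(t^{p^i})$ shows that, up to a bounded series,
\[
\mu(\iota(t))=\sum_{m\geq1}\frac{c_0a_m+\dots+c_ra_{m/p^r}}{m}\,t^m.
\]
Applying it to $(x\oplus y)^{p^i}\equiv x^{p^i}\oplus y^{p^i}$ shows that
\begin{equation}\label{eq:quasi}
\mu(x\oplus y)-\mu(x)-\mu(y)\quad\text{is bounded.}
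\end{equation}
It remains to prove that $\mu$ is bounded if $\mu\circ\iota$ is, the converse being clear.

A point of $\widehat\cJ$ over a finite extension of $\Z_p$ is a line bundle $\mathcal N$ of degree zero with trivial reduction. Since $\rH^1(\cX_{\F_p},\cO(2g\infty))=0$, the section $1$ on the special fibre lifts to a section of $\mathcal N(2g\infty)$. Its $2g$ zeros reduce to $\infty$. Hence every point of the open unit polydisc of $\widehat\cJ$ is a sum of $2g$ points of the form $\iota(t)$ with $|t|<1$. The series $\mu$ converges on this polydisc. If $\mu\circ\iota$ is bounded, then \eqref{eq:quasi} shows that the values of $\mu$ on the polydisc are bounded. By Cauchy's inequalities, so are its coefficients.
\end{proof}

In particular the congruences do not depend on the choice of the parameter $t$ over $\Z_p$. We also need a standard inequality between Hodge and Newton numbers.

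\begin{lemma}\label{l:slope}
If $M\subset H_p$ is stable under $F$, then $\dim(M\cap S_p)\leq\ord_p\det(F|M)$.
\end{lemma}

\begin{proof}
Work over a finite extension of $\Q_p$ over which $M$ is defined, with ring of integers $\cO'$. Let $\Lambda$ be the intersection of $M$ with $\rH^1_{\dR}(\cJ/\Z_p)\otimes\cO'$. This lattice is stable under $F$, and $\Lambda\cap S_p$ is a direct summand of it. Frobenius kills regular differentials modulo $p$, so $F(\Lambda\cap S_p)\subset p\Lambda$.
\end{proof}

\begin{remark}\label{r:ordinary}
Taking $M=U$ gives $S_p\cap U=0$. So at an ordinary prime we have $S_p\simeq H_p/U$, and $V$ is diagonalizable on this space with unit eigenvalues. An eigenvector with eigenvalue $\alpha$ satisfies $(T-\alpha)(T-p/\alpha)$. This recovers the known existence of a basis of ASD forms at ordinary primes.
\end{remark}

\section{Forms with algebraic coefficients}\label{s:algebraic}

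We attach to each $f\in S$ a subspace of $H$ which does not depend on any prime, and we state that it governs the congruences of $f$. The proof of this statement is postponed to \S\ref{s:lifting}. The rest of the section derives the theorems of the introduction.

Let $\cE\subset\End_{\Qb}(H)$ be the $\Qb$-span of the operators $\varphi^*$, for $\varphi\in\End(J_{\Qb})$. It is a semisimple algebra which preserves $S$. It is also the span of the operators induced by algebraic correspondences on $X$.

\begin{definition}
The \emph{hull} of $f\in S$ is the subspace
\[
H_f=\{\eta\in H\ :\ e\eta=0\text{ for all }e\in\cE\text{ such that }ef=0\}.
\]
We put $S_f=H_f\cap S$.
\end{definition}

\begin{remark}\label{r:idempotent}
Since $\cE$ is semisimple, the annihilator of $f$ is $\cE(1-e_f)$ for some idempotent $e_f$. Then
\[
H_f=e_fH,\qquad S_f=e_fS,\qquad \cE f\simeq\cE e_f.
\]
A nonzero $f$ is a geometric eigenform if and only if $\dim S_f=1$. Indeed, in that case $f$ spans an eigenspace of $e_f$ on $S$. Conversely, if $f$ spans the kernel of $e-a$ on $S$, with $e\in\cE$ and $a\in\Qb$, then $S_f$ is contained in this kernel.
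\end{remark}

\begin{theorem}\label{t:hull}
Let $p$ be a good prime, $f\in S$ and $Q\in\Qb_p[T]$. Then $f$ satisfies the linear congruence $Q$ if and only if $Q(V)H_f\subset U$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:A}]
Suppose that $f$ satisfies $Q=T^2-A_pT+B_p$. The roots $\alpha,\beta$ of $Q$ have nonnegative valuations with sum $1$. By Theorem~\ref{t:hull}, the $F$-stable space
\[
M=\{\eta\in H_p\ :\ Q(V)\eta\in U\}
\]
contains $H_f$. The eigenvalues of $F$ on $M/U$ belong to $\{p/\alpha,p/\beta\}$, and they are simple by hypothesis. Those on $U$ are units. Lemma~\ref{l:slope} gives
\[
\dim S_f\leq\ord_p\det(F|M)\leq\ord_p(p/\alpha)+\ord_p(p/\beta)=1,
\]
so $f$ is a geometric eigenform.

For the converse, the endomorphisms of $J$ reduce to endomorphisms defined over $\F_p$, so $V$ commutes with $\cE$. The isomorphism $S_p\simeq H_p/U$ of Remark~\ref{r:ordinary} is $\cE$-linear. Hence $e_f(H_p/U)$ is the line spanned by $f$, and this line is stable under $V$. We conclude by Remark~\ref{r:ordinary}.
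\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B}]
Here $\cE=\Qb$, so $H_f=H$ for every nonzero $f\in S$. If such an $f$ satisfies $Q$, then $Q(V)$ kills $H_p/U$ by Theorem~\ref{t:hull}. With Proposition~\ref{p:dictionary}, this proves (1).

For (2), consider an ASD form all of whose quotients of coefficients are algebraic. The coefficients $a_n$ span the dual of $S$, so a nonzero multiple of the form lies in $S$. Thus $(V-\alpha)(V-\beta)$ kills $H_p/U$, with $\alpha,\beta$ as in the preceding proof. In other words, every root of $P_p$ of valuation less than $1$ is equal to $\alpha$ or $\beta$. Recall that the roots of $P_p$ have valuations in $[0,1]$ and are permuted by $\gamma\mapsto p/\gamma$. If one of $\alpha,\beta$ is a unit, say $\alpha$, then $\ord_p\beta=1$ and all roots lie in $\{\alpha,p/\alpha\}$. Otherwise no root has valuation $0$, so none has valuation $1$, and all roots lie in $\{\alpha,\beta\}$. Both cases contradict the hypothesis.
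\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:C}]
Let $f$ be a member of the basis. By Theorem~\ref{t:A}, the space $\Hom_\cE(\cE f,S)\simeq e_fS$ has dimension one. So $\cE f$ is a simple module which occurs only once in $S$, and $e_f$ is a primitive idempotent. As $f$ runs through the basis, these modules span $S$. Hence $S$ is multiplicity free, and every primitive idempotent of $\cE$ has rank at most one on $S$.

The cup product identifies $H/S$ with the dual of $S$, and $\cE$ is stable under the adjunction $e\mapsto e^\dagger$, which is the Rosati involution. The idempotent $e_f^\dagger$ is again primitive. Therefore
\[
\dim H_f=\dim e_fS+\dim e_f^\dagger S\leq2.
\]

Now work at a good prime $\ell$ with $L\subset\Q_\ell$. Then $F$ commutes with $e_f$. Apply Lemma~\ref{l:slope} to $e_fH_\ell$ and to $(1-e_f)H_\ell$. The two inequalities add up to $g\leq g$, so both are equalities, and $\ord_\ell\det(F|e_fH_\ell)=1$. If $\dim H_f=2$, the characteristic polynomial of $V$ on $e_fH_\ell$ has the shape required in Definition~\ref{d:ASD}, and it kills $f$. If $\dim H_f=1$, then $Vf=\alpha f$ with $\alpha$ a unit, and $(T-\alpha)(T-\ell/\alpha)$ has the required shape. In both cases $f$ is an ASD form by Proposition~\ref{p:dictionary}. The last assertion follows from Chebotarev's theorem.
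\end{proof}

By Belyi's theorem \cite{Bel}, every pointed curve over a number field is of the form $(X,\infty)$ for some $\Gamma$. We may therefore give examples by equations.

\begin{example}
Let $X$ be the curve $y^2=x^5-x-1$ with its point at infinity. The quintic has Galois group $\mathfrak S_5$, so $\End(J_{\Qb})=\Z$ by Zarhin's theorem \cite{Zar}. Take the parameter $t$ with $x=t^{-2}$ and write
\[
(1-t^8-t^{10})^{-1/2}=\sum b_nt^n.
\]
The space $S$ is spanned by the two forms with coefficients $b_{n-1}$ and $b_{n-3}$. The curve has $1$ point over $\F_3$ and $15$ points over $\F_9$, which gives
\[
P_3=T^4-3T^3+7T^2-9T+9=\prod_{\pm}\Bigl(T^2-\tfrac{3\pm\sqrt5}{2}\,T+3\Bigr).
\]
The prime $3$ is ordinary. By Remark~\ref{r:ordinary} and Theorem~\ref{t:B}, for each sign there is exactly one $c\in\Qb_3$ such that the form with coefficients $a_n=b_{n-1}+c\,b_{n-3}$ is an ASD form with $A_3=(3\pm\sqrt5)/2$ and $B_3=3$. Both values of $c$ are transcendental.
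\end{example}

\begin{example}
Let $X$ be a curve $y^3=h(x)$, with $h$ a separable quartic, such that $\End(J_{\Qb})=\Z[\zeta_3]$. The eigenspaces of $\zeta_3$ on $S$ are spanned by $dx/y$ and by the pair $dx/y^2$, $x\,dx/y^2$. So the multiples of $dx/y$ are the only geometric eigenforms. Let $p\equiv1\pmod3$ be a good ordinary prime such that $P_p$ has simple roots. By Theorem~\ref{t:A} and its proof, exactly one of the three ASD forms of Remark~\ref{r:ordinary} is proportional to a form with algebraic coefficients.
\end{example}

\begin{example}\label{e:multiple}
Suppose that $\cJ_{\F_p}$ is isogenous to a power of an elliptic curve with trace $a$. Then $V^2-aV+p=0$, and every nonzero form is an ASD form at $p$. This is a condition on the special fibre alone, and it does not force $J$ to have nontrivial endomorphisms. Some hypothesis on $P_p$ is therefore needed in Theorem~\ref{t:A}.
\end{example}

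\section{Functions on the tube of an abelian subvariety}\label{s:tube}

This section is local. We show that there are few analytic sections of a line bundle on the tube of an abelian subvariety, if they are counted up to a given precision. The reason is that the conormal bundle is trivial.

Let $\cO_v$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\pi$ and residue field $k$. Let $\cA$ be an abelian scheme over $\cO_v$ of relative dimension $n$, and let $\cL$ be a line bundle on $\cA$. Local trivializations of $\cL$ define an absolute value $|s(P)|$ for a section $s$ of a power of $\cL$ at a point $P$ of the generic fibre. Let $Z\subset\cA_k$ be an abelian subvariety of dimension $b$ and codimension $c=n-b$. We denote by $\cI\subset\cO_\cA$ its ideal, which contains $\pi$.

\begin{lemma}\label{l:count}
There is a constant $C$ such that, for all integers $D,N\geq1$,
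\[
\log\#\,\rH^0(\cA,\cL^D\otimes\cO_\cA/\cI^N)\leq C\,N^{c+1}D^b.
\]
\end{lemma}

\begin{proof}
The schemes $Z$ and $\cA$ are regular, so $\cI^j/\cI^{j+1}$ is the $j$-th symmetric power of $\cI/\cI^2$. There is an exact sequence
\[
0\to\cO_Z\cdot\pi\to\cI/\cI^2\to\mathcal N^\vee_{Z/\cA_k}\to0,
\]
and the conormal bundle on the right is trivial of rank $c$. Hence $\cO_\cA/\cI^N$ has a filtration with $\binom{N+c}{c+1}$ graded pieces, all isomorphic to $\cO_Z$. Finally, $\dim_k\rH^0(Z,\cL^D)=O(D^b)$ and $k$ is finite.
\end{proof}

Cover $Z$ by finitely many affine open subsets $\Spf R_\alpha$ of the $\pi$-adic completion of $\cA$, on each of which $\cL$ is trivial and $\cI=(\pi,y_1,\dots,y_c)$. Over such a chart, the tube $\tube$ is defined by the inequalities $|y_i|<1$. The inequalities $|y_i|\leq|\pi|$ define a smaller tube $[Z]$, which does not depend on the chosen generators.

\begin{lemma}\label{l:order}
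Let $\Spf R$ be an affine open subset of one of the charts, and let $s\in R$. Then $s\in\cI^N$ if and only if $|s|\leq|\pi|^N$ on the part of $[Z]$ lying over $\Spf R$.
\end{lemma}

\begin{proof}
The condition is clearly necessary. Suppose that $s\in\cI^j\setminus\cI^{j+1}$ with $j<N$. Write $s=G(\pi,y_1,\dots,y_c)$, where $G$ is a form of degree $j$ whose coefficients lie in $R$ but not all in $\cI$. Since $Z$ is reduced, there are a $\bar k$-point $z$ of $Z\cap\Spf R$ and a vector $\xi\in\bar k^c$ such that the reduction of $G$ at $z$ does not vanish at $(1,\xi)$. Since $Z$ is smooth of codimension $c$, the map $y=(y_1,\dots,y_c)$ is smooth at $z$. So $z$ lifts to a point $P$, over an unramified extension, such that $y(P)/\pi$ is integral and reduces to $\xi$. Then $P\in[Z]$ and $|s(P)|=|\pi|^j>|\pi|^N$.
\end{proof}

Over each chart, the affinoid defined by $|y_i|^2\leq|\pi|$ lies between the two tubes. Let $\cR_\alpha$ be the ring of functions on this affinoid which can be written as
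\begin{equation}\label{eq:series}
\sum_{\nu\in\mathbb N^c}r_\nu\,(y_1^2/\pi)^{\nu_1}\cdots(y_c^2/\pi)^{\nu_c},\qquad r_\nu\in R_\alpha,\quad r_\nu\to0.
\end{equation}
The ring of all analytic functions on the affinoid is $\cR_\alpha[1/p]$.

\begin{definition}
An analytic section of $\cL^D$ on $\tube$ is \emph{integral} if it belongs to $\cR_\alpha$ over each chart. We denote the group of integral sections by $\Sigma_D$.
\end{definition}

Products of integral sections are integral, and so are the sections of $\cL^D$ on $\cA$. Every analytic section on $\tube$ becomes integral after multiplication by a power of $p$.

\begin{proposition}\label{p:index}
There is a constant $C$ such that, for all $D,N\geq1$, the subgroup
\[
\{\Phi\in\Sigma_D\ :\ |\Phi|\leq|\pi|^N\text{ on }[Z]\}
\]
has index at most $\exp(C\,N^{c+1}D^b)$ in $\Sigma_D$.
\end{proposition}

\begin{proof}
Write $\Phi\in\Sigma_D$ in the form \eqref{eq:series} over a chart. Let $s_\alpha$ be $\pi^N$ times the sum of the terms with $|\nu|<N$. It belongs to $R_\alpha$. On $[Z]$ we have $|y_i^2/\pi|\leq|\pi|$, and therefore
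\[
|\pi^N\Phi-s_\alpha|\leq|\pi|^{2N}.
\]
By Lemma~\ref{l:order}, this inequality determines $s_\alpha$ modulo $\cI^{2N}$, and the classes so obtained agree on the intersections of the charts. They define a homomorphism
\[
\Sigma_D\longrightarrow\rH^0(\cA,\cL^D\otimes\cO_\cA/\cI^{2N}).
\]
If $\Phi$ is in its kernel, then $|s_\alpha|\leq|\pi|^{2N}$ on $[Z]$, so $|\Phi|\leq|\pi|^N$ on $[Z]$. The result follows from Lemma~\ref{l:count}.
\end{proof}

\section{Differentials vanishing on a subvariety of the reduction}\label{s:lifting}

We now prove the transcendence statement on which the paper rests, and deduce Theorem~\ref{t:hull} from it. Throughout the section we fix a prime $p$, and a bar denotes reduction at $p$.

\begin{theorem}\label{t:lifting}
Let $A$ be an abelian variety over $\Qb$ with good reduction at $p$, and let $\omega\in\rH^0(A,\Omega^1)$. Let $B$ be the largest abelian subvariety of $A$ on which $\omega$ vanishes, and let $\psi\colon A\to A/B$ be the quotient map. Let $h\colon Y\to\bar A$ be a homomorphism of abelian varieties over $\overline\F_p$ such that $h^*\omega=0$ in $\rH^1_{\rig}(Y)$. Then $\bar\psi\circ h=0$.
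\end{theorem}

We use the following special case of Philippon's zero estimate.

\begin{theorem}[{\cite[Th\'eor\`eme 2.1]{Phi}}]\label{t:philippon}
Let $A\subset\mathbb P^r$ be a complex abelian variety of dimension $n$, let $G=A\times\Ga$, and let $W$ be a subspace of $\Lie G$. There is a constant $C$ with the following property. Let $D,M\geq1$ be integers. Consider a polynomial, homogeneous of degree $D$ in the coordinates of $\mathbb P^r$ and of degree at most $D$ in the coordinate of $\Ga$, which is not identically zero on $G$. If it vanishes at the origin along $W$ to order greater than $(n+1)M$, then there is a connected algebraic subgroup $G'\neq G$ such that
\[
M^{\dim W/(W\cap\Lie G')}\leq C\,D^{\dim G/G'}.
\]
\end{theorem}

\begin{corollary}\label{c:zero}
Suppose that $n\geq1$ and that $W$ is the graph of a linear form $\omega$ on $\Lie A$ which vanishes on no nonzero abelian subvariety. Then the order of vanishing of such a polynomial at the origin along $W$ is $O(D^{1+1/n})$.
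\end{corollary}

\begin{proof}
The subspace $W$ is a hyperplane. If $\Lie G'\not\subset W$, the two exponents in Theorem~\ref{t:philippon} are equal and positive, so $M=O(D)$. Suppose that $\Lie G'\subset W$. A connected subgroup of $G$ is of the form $B\times0$ or $B\times\Ga$, with $B$ an abelian subvariety. Here only the first form is possible, and $\omega$ vanishes on $B$. So $G'=0$ and $M^n\leq CD^{n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lifting}]
The variety $A/B$ has good reduction, and $\omega=\psi^*\omega'$ for a differential $\omega'$ on $A/B$. Let $Z$ be the image of $\bar\psi\circ h$. The surjection $Y\to Z$ has a section up to isogeny, so it induces an injection on $\rH^1_{\rig}$. Hence the class of $\omega'$ vanishes on $Z$. Replacing $(A,\omega)$ by $(A/B,\omega')$, we are reduced to deriving a contradiction from the following hypotheses:
\begin{itemize}
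\item $\omega$ vanishes on no nonzero abelian subvariety of $A$;
\item the class of $\omega$ vanishes on an abelian subvariety $Z\subset\bar A$ of dimension $b\geq1$.
\end{itemize}
Put $n=\dim A$ and $c=n-b$, so that $c+1\leq n$.

\smallskip
\emph{Step 1: the setting.} Choose a number field $K'$ over which $A$ and $\omega$ are defined, and whose residue field at the place $v$ given by $p$ is a field of definition of $Z$. Let $\cA\subset\mathbb P^r$ be the abelian scheme extending $A$ over the local ring of $K'$ at $v$, embedded so that the origin is $(1:0:\dots:0)$. Put $\cL=\cO(1)$ and $x_i=X_i/X_0$. After renumbering, $x=(x_1,\dots,x_n)$ is a system of formal coordinates along the zero section. We use the notation of \S\ref{s:tube} over the completion at $v$.

For a smooth rigid space, the closed $1$-forms modulo the exact ones inject into the first de Rham cohomology group. So the second hypothesis means that $\omega=d\lambda$ for an analytic function $\lambda$ on $\tube$. We normalize it by $\lambda(0)=0$. After multiplying $\omega$ by a power of $p$, we may assume that $\lambda$ is integral. The expansion of $\lambda$ at the origin is the formal primitive of $\omega$, and it belongs to $K'[[x]]$.

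From now on $D$ is a large integer, and implied constants do not depend on it. Put
\[
E=D^{1+\frac1n},\qquad N=\bigl\lfloor D^{1+\frac1n+\frac1{2n^2}}\bigr\rfloor.
\]

\smallskip
\emph{Step 2: the auxiliary section.} Choose a maximal set of monomials $s$ of degree $D$ in $X_0,\dots,X_r$ which are linearly independent on $A$. Their number is at least $D^n/n!$ and is $O(D^n)$. Consider the sections
\[
\Phi=\sum_s\sum_{j=0}^D m_{s,j}\,s\,\lambda^j\ \in\Sigma_D,\qquad m_{s,j}\in\Z.
\]
There are at least $\exp(ED^{n+1}/n!)$ families $(m_{s,j})$ with $0\leq m_{s,j}\leq e^E$. On the other hand, since $c+1\leq n$,
\[
N^{c+1}D^b\leq D^{n+1}D^{(c+1)\left(\frac1n+\frac1{2n^2}\right)}\leq D^{n+1}D^{1+\frac1{2n}}=o(ED^{n+1}).
\]
By Proposition~\ref{p:index} and the box principle, there is a nonzero family with $|m_{s,j}|\leq e^E$ such that
\begin{equation}\label{eq:small}
|\Phi|\leq|\pi|^N\quad\text{on }[Z].
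\end{equation}

\smallskip
\emph{Step 3: a nonzero Taylor coefficient.} Write $\Phi/X_0^D=\sum_\tau\phi_\tau x^\tau\in K'[[x]]$. The polynomial $\sum m_{s,j}\,s\,u^j$, where $u$ is the coordinate of $\Ga$, is not identically zero on $A\times\Ga$. The formal subgroup tangent to the graph of $\omega$ is given by $u=\lambda(x)$. By the first hypothesis and Corollary~\ref{c:zero}, there is a multi-index $\tau$ with
\[
\phi_\tau\neq0,\qquad|\tau|=O(E).
\]
The polydisc $|x_i|\leq|\pi|$ around the origin is contained in $[Z]$, because $0\in Z$. So \eqref{eq:small} and Cauchy's inequalities give
\begin{equation}\label{eq:upper}
|\phi_\tau|_v\leq|\pi|^{N-|\tau|}.
\end{equation}

\smallskip
\emph{Step 4: the size of this coefficient.} Write $\lambda=\sum\lambda_\sigma x^\sigma$. The series $x_1,\dots,x_r$ and
\[
\sum_{i=1}^nx_i\frac{\partial\lambda}{\partial x_i}=\sum_\sigma|\sigma|\,\lambda_\sigma x^\sigma
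\]
are algebraic over $K'(x)$ and have no constant term. By Eisenstein's theorem there is an integer $\Delta\geq1$ such that, in each of them, $\Delta^{|\sigma|}$ times the coefficient of $x^\sigma$ is an algebraic integer. A product of positive integers whose sum is at most $|\tau|$ divides $|\tau|!$. It follows that
\[
\gamma=\Delta^{|\tau|}\,|\tau|!\,\phi_\tau
\]
is a nonzero algebraic integer of $K'$.

There is a $\rho\in(0,1)$ such that, for every embedding $K'\to\C$, the series $x_1,\dots,x_r,\lambda$ converge and have modulus at most $1$ on the complex polydisc of radius $\rho$. So every conjugate of $\phi_\tau$ has modulus $O(D^{n+1}e^E\rho^{-|\tau|})$, and
\[
\log|\mathrm{Norm}_{K'/\Q}(\gamma)|=O(E\log E).
\]
By \eqref{eq:upper}, the same norm is at least $p^{N-|\tau|}$ in absolute value. Thus $N=O(E\log E)$. This is false for large $D$, since $N/E$ grows like $D^{1/(2n^2)}$.
\end{proof}

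\begin{proof}[Proof of Theorem~\ref{t:hull}]
Since $f\in H_f$, the condition is sufficient by Proposition~\ref{p:dictionary}. We prove that it is necessary.

Let $R=\sum_{i=0}^mr_iT^i$ be the monic polynomial of least degree over $\Qb_p$ with $R(F)f=0$. It divides $P_p$, so its coefficients are algebraic. We claim that
\begin{equation}\label{eq:claim}
R(F)H_f=0.
\end{equation}

Put $A=J_{\Qb}^{m+1}$. For $\eta\in H$, let $\Omega_\eta=\sum r_i\,\pr_i^*\eta\in\rH^1_{\dR}(A)$. Let $\mathrm{Fr}$ be the Frobenius endomorphism of $\cJ_{\F_p}$, and let
\[
h=(1,\mathrm{Fr},\dots,\mathrm{Fr}^m)\colon\bar J\to\bar A.
\]
Then $h^*\Omega_\eta=R(F)\eta$. In particular $\Omega_f$ is a regular differential over $\Qb$ with $h^*\Omega_f=0$. Let $B$ and $\psi$ be attached to $\Omega_f$ as in Theorem~\ref{t:lifting}, so that $\bar\psi\circ h=0$.

By Poincar\'e's reducibility theorem, $B$ is the image of an endomorphism $\varepsilon$ of $A$. Let $\varepsilon_j\colon J\to A$ be the restriction of $\varepsilon$ to the $j$-th factor. For all $\eta\in H$ we have
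\[
\varepsilon_j^*\Omega_\eta=e_j\eta,\qquad\text{where }e_j=\sum_ir_i\,(\pr_i\circ\varepsilon_j)^*\in\cE.
\]
Since $\Omega_f$ vanishes on $B$, each $e_j$ kills $f$. Now let $\eta\in H_f$. By the definition of the hull, each $e_j$ kills $\eta$, so $\varepsilon^*\Omega_\eta=0$. As $\varepsilon$ maps $A$ onto $B$, the restriction of $\Omega_\eta$ to $B$ is zero. Hence $\Omega_\eta=\psi^*\xi$ for some $\xi\in\rH^1_{\dR}(A/B)$, and
\[
R(F)\eta=h^*\Omega_\eta=(\bar\psi\circ h)^*\xi=0.
\]
This proves \eqref{eq:claim}.

Finally, let $P_U$ be the characteristic polynomial of $F$ on $U$, so that $U=\ker P_U(F)$. Let $r\geq\deg Q$ and put $\widetilde Q(T)=P_U(T)\,T^rQ(p/T)$. For $\eta\in H_p$, the condition $Q(V)\eta\in U$ is equivalent to $\widetilde Q(F)\eta=0$. If $f$ satisfies $Q$, then $\widetilde Q(F)f=0$ by Proposition~\ref{p:dictionary}, so $R$ divides $\widetilde Q$. By \eqref{eq:claim} we get $Q(V)H_f\subset U$.
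\end{proof}

\section{Higher weight}\label{s:higher}

For $k>2$, the congruences \eqref{eq:ASD} are governed by Frobenius on the cohomology of $X$ with coefficients in a symmetric power of the cohomology of the universal elliptic curve \cite{Scholl}. It is natural to expect an analogue of Theorem~\ref{t:hull}, with $\cE$ replaced by the endomorphism algebra of the corresponding motive. We do not prove this.

The difficulty lies in Lemma~\ref{l:count}. In weight two we could pass from the curve to its Jacobian, where the graph of Frobenius has trivial conormal bundle. In higher weight there is in general no abelian variety to pass to. On $X\times X$ itself, the conormal bundle of the graph of Frobenius has degree $p(2g-2)$. When this is positive, its powers have too many sections for Step~2 of the proof of Theorem~\ref{t:lifting} to go through.

\end{document}
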